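# Finding All Linear Identities between Series of Andrews–Gordon Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm which takes finitely many convergent $q$-hypergeometric multisums, infinite products included, and returns all linear relations between them with coefficients rational in $q$. It thus finds identities of Rogers–Ramanujan type, proves them, and proves that there are no others among the given series. No modularity, free parameter or finite version is needed. The main step is an effective bound for the degrees of a set of generating relations. It comes from a descent based on the map $\tau\mapsto-1/\tau$, together with a zero estimate for Nahm sums which is linear in the degree.

*2020 Mathematics Subject Classification:* 11P84; 33D15; 33F10; 11J91

## 1 Introduction and statement of results

Many results on $q$-series say that a multiple sum equals an infinite product, or a combination of a few products. We use the notation of [GR]:
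$$(a)_\infty=(a;q)_\infty=\prod_{j\ge0}(1-aq^j),\qquad (a)_k=\frac{(a)_\infty}{(aq^k)_\infty}.$$
Several arguments stand for a product. We write $\mathbb N=\{0,1,\dots\}$, and $(q)_n=(q)_{n_1}\cdots(q)_{n_r}$ for a vector $n$. The model result is the following [A].

**Theorem 1.1 (Andrews–Gordon identities).** *For $r\ge2$ and $1\le i\le r$,*
$$\sum_{s_1\ge\dots\ge s_{r-1}\ge0}\frac{q^{s_1^2+\dots+s_{r-1}^2+s_i+\dots+s_{r-1}}}{(q)_{s_1-s_2}\cdots(q)_{s_{r-2}-s_{r-1}}(q)_{s_{r-1}}}=\frac{(q^{i},q^{2r+1-i},q^{2r+1};q^{2r+1})_\infty}{(q)_\infty}.$$

Changing the linear terms in such a sum often gives several products, with coefficients depending on $q$. One of the $m$-versions of Garrett, Ismail and Stanton [GIS] is
$$\sum_{n\ge0}\frac{q^{n^2+3n}}{(q)_n}=\frac{q^{-3}(1+q)}{(q^2,q^3;q^5)_\infty}-\frac{q^{-3}}{(q,q^4;q^5)_\infty}.$$
Dousse, Jouhet and Konan [DJK] obtained many sum-of-products formulas from a bilateral form of the Bailey lattice of [AAB]; see also [BD]. All these are instances of one problem: given series $S_1,\dots,S_s$, find all rational functions $R_1,\dots,R_s$ such that
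$$R_1(q)S_1(q)+\dots+R_s(q)S_s(q)=0.\tag{1.1}$$

The known methods need some extra input. The Bailey machinery needs a suitable Bailey pair. The Wilf–Zeilberger method [WZ] needs a finite version [P, Si] or a free parameter [CHM]; see [Ba, Go] for recent certificate-based methods. The Sturm bound [Stu] applies once all the series are known to be modular; see [C] for extensions. Such input can be hard to find. The Kanade–Russell conjectures modulo 9 [KR], which evaluate double sums, were open for more than ten years before Xia [X] and Mizuno [M] proved them.

Moreover, verifying a proposed identity is only part of the problem. If no relation (1.1) exists, a search through coefficients of increasing degree never ends.

We solve the problem for the following class of series.

**Definition 1.2.** A *multisum* is a series
$$S(q)=\sum_{n\in\mathcal P\cap\mathbb Z^r}p(n)\,q^{Q(n)}\prod_{j=1}^J\bigl(\zeta_jq^{L_j(n)};q^{d_j}\bigr)_\infty^{\varepsilon_j},$$
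where:

- $r\ge0$ and $\mathcal P$ is a rational polyhedron;
- $p$ is a quasi-polynomial with algebraic coefficients;
- the $\zeta_j$ are roots of unity, the $d_j$ are positive integers, and $\varepsilon_j=\pm1$;
- the $L_j$ are rational affine functions with positive integer values on $\mathcal P\cap\mathbb Z^r$;
- $Q$ is a rational polynomial of degree at most 2, which on $\mathcal P\cap\mathbb Z^r$ takes integer values and tends to $+\infty$ with $|n|$.

Finite Pochhammer symbols and $q$-binomial coefficients are quotients of infinite products, so they may appear in the summand. After replacing $q$ by a power if necessary, finite sums of multisums include all Nahm sums, all products with periodic integer exponents, Ramanujan's mock theta functions, false theta series and multiple $q$-zeta values.

**Theorem 1.3 (main theorem).** *There is an algorithm which, given multisums $S_1,\dots,S_s$, computes a basis of the space of solutions $(R_1,\dots,R_s)\in\overline{\mathbb Q}(q)^s$ of (1.1).*

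Call a symmetric integer matrix $A$ *admissible* if $x^TAx>0$ for all nonzero $x\in\mathbb R_{\ge0}^r$.

**Corollary 1.4.** *There are algorithms for the following tasks.*

1. *Decide whether a multisum is a $\overline{\mathbb Q}(q)$-linear combination of given periodic products, and if so find the coefficients.*
2. *Decide whether a multisum is a rational function.*
3. *Find all polynomial relations over $\overline{\mathbb Q}(q)$, of degree at most a given bound, between given multisums.*
4. *Given an admissible matrix $A$ with even diagonal, decide whether all the series $\sum_{n\in\mathbb N^r}q^{n^TAn/2+b\cdot n}/(q)_n$, $b\in\mathbb Z^r$, are $\overline{\mathbb Q}(q)$-linear combinations of given periodic products.*

Theorem 1.3 has an analogue for Mahler functions [AF], where a functional equation in the variable is given. For a general multisum, neither a Mahler equation nor a differential equation in $q$ is available.

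The proof reduces to two bounds for Nahm sums. Fix a finite set of admissible matrices and an even integer $M\ge2$, and put $t=q^{1/M}$. For $A$ in this set, of size $r\ge1$, and $b\in M^{-1}\mathbb Z^r$, let $\mathbf f_b$ be the vector with entries
$$\sum_{\substack{n\in\mathbb N^r\\ n\equiv\gamma \bmod M}}n^\alpha\,\frac{q^{n^TAn/2+b\cdot n}}{(q)_n}\in\mathbb Z((t)),\tag{1.2}$$
where $\gamma\in(\mathbb Z/M\mathbb Z)^r$, $\alpha\in\mathbb N^r$ and $\alpha_1+\dots+\alpha_r\le M$. Proposition 2.3 gives a computable $R_0$ such that the series (1.2) with $|b|\le R_0$ span all the others over $\mathbb Q(t)$. Let $F_1,\dots,F_d$ be these generators, for all the matrices together.

For a Laurent polynomial $P$ in $t$, its *degree* is the largest absolute value of an exponent, and its *norm* $\|P\|$ is the sum of the absolute values of its coefficients. We write $\mathrm i=\sqrt{-1}$.

**Theorem 1.5 (zero estimate).** *One can compute $\Lambda$ with the following property. Let $B\ge1$, and let $P_1,\dots,P_d\in\mathbb Z[\mathrm i][t^{\pm1}]$ have degree at most $B$ and norm at most $e^B$. Then $H=\sum P_iF_i$ is either zero or satisfies $\operatorname{ord}_tH\le\Lambda B$.*

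**Theorem 1.6 (degree bound).** *One can compute $B_0$ such that the $\mathbb Q(t)$-linear relations between $F_1,\dots,F_d$ are spanned by relations whose coefficients lie in $\mathbb Z[t^{\pm1}]$ and have degree at most $B_0$ and norm at most $e^{B_0}$.*

Theorem 1.5 is a counterpart of Shidlovskii's lemma for linear differential systems [Sh]. Theorem 1.6 is what makes the search for relations finite.

Both theorems come from one lemma. Like the relation defining a Bailey pair, it expresses a sequence as a transform of another one. Here the bases are
$$q=e(\tau)\quad\text{and}\quad\tilde q=e(-1/\tau),\qquad\text{where } e(x)=e^{2\pi\mathrm ix}.$$

**Lemma 1.7 (key lemma).** *Let $I\subset(0,\infty)$ be a compact interval with rational endpoints. One can compute $\rho,c,C>0$ such that the following holds on $\Omega=\{\tau:\operatorname{Re}\tau\in I,\ |\operatorname{Im}\tau|\le\rho\}$. There is a holomorphic function $\xi(\nu;\tau)$ on $\mathbb C\times\Omega$ with*
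$$|\xi(\nu;\tau)|\le C\exp\bigl(-c(\operatorname{Re}\nu)^2+C(\operatorname{Im}\nu)^2\bigr)\tag{1.3}$$
*and, for $\operatorname{Im}\tau>0$ and all $n\in\mathbb Z$,*
$$\frac1{(q;q)_n}=\sum_{m\ge0}\frac{\xi(n-m/\tau;\tau)}{(\tilde q;\tilde q)_m}.\tag{1.4}$$

The kernel is built from Faddeev's quantum dilogarithm [F]. The idea of relating $q$-series to $\tilde q$-series by functions which extend across the real axis comes from state integrals and holomorphic quantum modular forms; see Garoufalidis–Kashaev [GK], Garoufalidis–Zagier [GZ] and Garoufalidis–Wheeler [GW]. We prove an approximate form of this property, valid for all the series (1.2). We then combine it with auxiliary functions in the manner of Siegel and with an integrality argument in the manner of Borel and Pólya. The count of sample points in Section 5 is the Nyquist density count of sampling theory [L].

The idea of the descent is as follows. Near a large real $\tau$, a polynomial of degree $m$ in $\tilde q$ oscillates like one of degree $m/\tau^2$ in $q$. Relations of large degree in $\tilde q$ therefore produce relations of smaller degree in $q$. But the same series $F_i$ occur on both sides, so the minimal degree cannot be large.

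Throughout, $C$ and $c$ are positive constants which may change from line to line. They are computable from the data, and so are all thresholds implied by "large" and "small". The minima on compact sets used below are semialgebraic problems with rational data, hence computable.

The paper is organised as follows. Section 2 reduces multisums to the $F_i$. Section 3 proves Lemma 1.7 and deduces a transformation formula. Section 4 proves Theorem 1.5. Section 5 proves Theorems 1.6 and 1.3 and Corollary 1.4. Section 6 lists open problems.

## 2 From multisums to finitely many Nahm sums

### 2.1 A normal form

We use Euler's expansions [GR, (II.1), (II.2)]
$$\frac1{(x)_\infty}=\sum_{k\ge0}\frac{x^k}{(q)_k},\qquad (x)_\infty=\sum_{k\ge0}\frac{(-x)^kq^{\binom k2}}{(q)_k}.\tag{2.1}$$
Let $\theta(a)=(a,q/a)_\infty$. For $\ell\in\mathbb N$ we have $\theta(a)=(-a)^\ell q^{\binom\ell2}\theta(aq^\ell)$. Expanding $(q^{1-\ell}/a)_\infty$ by (2.1) gives
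$$\frac{\theta(a)}{(aq^\ell)_\infty}=\sum_{k\ge0}\frac{(-a)^{\ell-k}q^{\binom{\ell-k}2}}{(q)_k}.\tag{2.2}$$
If $a$ is a positive integer power of $q$, then $\theta(a)=0$, and we first apply $a\,\partial/\partial a$ to (2.2). This replaces $\theta(a)$ by $\pm(q)_\infty^2$ times a power of $q$, and inserts the factor $\ell-k$ in the sum.

**Proposition 2.1 (normal form).** *Given multisums $S_1,\dots,S_s$, one can compute a finite set of admissible matrices, an even $M$, a nonzero series $U$, and an expression of each $US_i$ as a $\overline{\mathbb Q}[t^{\pm1}]$-linear combination of series (1.2).*

*Proof.* All rearrangements below are valid for formal series, because the exponents tend to infinity.

*Step 1: sums over an orthant.* By triangulation [Sta, Section 4.5], $\mathcal P\cap\mathbb Z^r$ is a computable finite disjoint union of sets $n_0+\mathbb Nv_1+\dots+\mathbb Nv_l$ with linearly independent $v_i$. Splitting into residue classes, we may replace the $v_i$ by any positive multiples. Using also $(x^k;q^k)_\infty=\prod_{\omega^k=1}(\omega x)_\infty$, we write each multisum as a finite sum of series
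$$\sum_{n\in\mathbb N^r}p(n)q^{Q(n)}\prod_j\bigl(\zeta_jq^{L_j(n)}\bigr)_\infty^{\varepsilon_j}.\tag{2.3}$$
Here $Q$ is rational, tends to infinity and has an integer Hessian $A$. Each $L_j$ has linear coefficients in $\mathbb N$ and a positive rational constant term.

*Step 2: making $A$ admissible.* Use the first formula in (2.1) and $1/(q)_k=(q^{k+1})_\infty/(q)_\infty$. Setting aside a power of $(q)_\infty$, we may then assume that all $\varepsilon_j=1$.

Since $Q\to\infty$, we have $x^TAx\ge0$ on $\mathbb R^r_{\ge0}$. Each zero in this orthant is a minimum, so the zero set is
$$Z=\{x\ge0:\ x_i(Ax)_i=0\text{ for all }i\}.$$
It is a union of cones of the fan cut out in the orthant by the hyperplanes $(Ax)_i=0$. After a barycentric subdivision of this fan, $Z$ meets each simplicial cone in a single face.

Decompose $\mathbb N^r$ along these cones as in Step 1, and make $p$ a polynomial by splitting into residue classes. In the new coordinates $(n',n'')$, where $n''$ corresponds to the face contained in $Z$,
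$$Q=Q'(n')+\sum_iK_i(n')\,n''_i.$$
The Hessian of $Q'$ is admissible. The $K_i$ are affine with integer linear coefficients, and they are positive because $Q\to\infty$.

Expand every product by the second formula in (2.1), with new indices $k_j$. The sum over $n''_i$ is then a polynomial in $1/(1-X)=(qX)_\infty/(X)_\infty$, where $X$ is $q$ raised to a positive affine function of $(n',k)$. What remains is a finite sum of series (2.3) with exponent
$$Q'(n')+\sum_j\left(\binom{k_j}2+k_jL_j(n',0)\right).$$
Its Hessian is admissible.

*Step 3: removing the products.* Multiply the summand in (2.3) by
$$\prod_i\frac{(q)_\infty}{(q)_{n_i}(q^{n_i+1})_\infty}=1.$$
Expand each infinite product in the numerator by (2.1), and each one in the denominator by (2.2) or its derivative. Each expansion adds either $k^2/2+k\ell(n)$ or $(\ell(n)-k)^2/2$ to the quadratic part, where $\ell$ is a linear form with coefficients in $\mathbb N$. Both preserve admissibility. We obtain a combination of series (1.2), divided by a nonzero product of factors $(\zeta q^a)_\infty$ with $a\in\mathbb Q$.

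When $A$ and $M$ vary, such combinations form a ring, and by (2.1) it contains every $(\zeta q^a)_\infty$. So we may take for $U$ the product of $(q)_\infty$ and all the denominators. ∎

### 2.2 Contiguous relations

Fix $A$ and $M$, and let $e_i$ be the $i$-th unit vector. Cancelling $1-q^{n_i}$ and shifting $n_i$ in (1.2) gives
$$\mathbf f_b=\mathbf f_{b+e_i}+q^{b_i+A_{ii}/2}\,T_i\,\mathbf f_{b+Ae_i}.\tag{2.4}$$
Here $T_i$ represents the shift $n\mapsto n+e_i$ on the functions $n^\alpha1_{n\equiv\gamma}$. The $T_i$ commute and are invertible over $\mathbb Z$, and each $T_i^M$ is unipotent.

Finite-dimensionality of the span of the $\mathbf f_b$ is an instance of $q$-holonomicity. We need a quantitative form. Call a *rule* an identity, valid for all $b$, of the shape
$$\chi\bigl(q^{\lambda\cdot b+a}\bigr)\,\mathbf f_b=\sum_{v\in\mathcal V}C_v(b)\,\mathbf f_{b+v}.$$
Here $\mathcal V\subset\mathbb Z^r$ is finite, $\lambda\in\mathbb Z^r$ and $a\in M^{-1}\mathbb Z$. The polynomial $\chi\in\mathbb Z[X]$ has $\chi(0)=1$ and all its roots on the unit circle. Each $C_v(b)$ is a fixed finite sum of integer matrices times powers of $t$ with exponents affine in $b$. The rule is *adapted* to $x\in\mathbb R^r$ if $x\cdot\lambda>0$ and $x\cdot v<0$ for all $v\in\mathcal V$.

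**Lemma 2.2.** *One can compute finitely many rules, each adapted to its own $\lambda$, such that every $x\ne0$ has an adapted rule.*

*Proof.* Partition $\mathbb R^r\setminus\{0\}$ into finitely many rational cones according to the ordering of the three numbers $0,x_i,(Ax)_i$ for each $i$. Fix one cone and an integer point $\lambda$ in it. Every $x$ in the cone has the same coordinate signs as $\lambda$, so $x\cdot\lambda>0$.

Suppose that for some $i$ the maximum of $0,\lambda_i,(A\lambda)_i$ is attained only once. Solving (2.4) for the corresponding term gives a rule with $\chi=1$, adapted to the whole cone.

Otherwise, for each $i$, either $\lambda_i=(A\lambda)_i=0$ or one of the following cases holds.

| case | condition | $u_i$ | $u_i'$ | $U_i(b)$ | $h_i$ |
|---|---|---|---|---|---|
| 1 | $\lambda_i=0>(A\lambda)_i$ | $e_i$ | $Ae_i$ | $1$ | $-(A\lambda)_i$ |
| 2 | $\lambda_i<0=(A\lambda)_i$ | $Ae_i$ | $e_i$ | $q^{b_i+A_{ii}/2}T_i$ | $\lambda_i$ |
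| 3 | $\lambda_i=(A\lambda)_i>0$ | $Ae_i-e_i$ | $-e_i$ | $-q^{b_i-1+A_{ii}/2}T_i$ | $\lambda_i$ |

In each case (2.4) can be written as
$$\mathbf f_b=U_i(b)\,\mathbf f_{b+u_i}+U_i'(b)\,\mathbf f_{b+u_i'},$$
with $x\cdot u_i=0>x\cdot u_i'$ on the cone. Since $U_i(b)$ is invertible, this moves $b$ by $u_i$ or by $-u_i$, up to terms whose shift $v$ satisfies $x\cdot v<0$.

Move by $h_iu_i$ for each $i$ in turn. The total shift is
$$\sum_ih_iu_i=A\lambda-\sum_{\text{case 3}}\lambda_ie_i-\sum_{\text{case 1}}(A\lambda)_ie_i=0.$$
The accumulated factor is $\pm q^{\lambda\cdot b+a}T$, with $T=\prod T_i^{\lambda_i}$ and $a$ constant. Hence $(1\mp q^{\lambda\cdot b+a}T)\mathbf f_b$ is a sum of terms with $x\cdot v<0$. Multiplying by the adjugate matrix gives a rule with $\chi(X)=\det(1\mp XT)$. ∎

**Proposition 2.3 (reduction).** *One can compute $R_0$ such that the following holds for the generators $F_1,\dots,F_d$ it defines. For every $R\ge1$ one can compute $D_R\in\mathbb Z[t]$, a product of at most $CR$ factors $1-\zeta t^j$ with $|\zeta|=1$ and $1\le j\le CR$. For $|b|\le R$, every entry of $D_R\mathbf f_b$ is a computable combination $\sum P_iF_i$, where the $P_i\in\mathbb Z[t^{\pm1}]$ have degree at most $CR^2$ and norm at most $e^{CR}$.*

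*Proof.* Being adapted is an open condition. So there is $\delta>0$ such that every unit vector $x$ has a rule with $x\cdot\lambda\ge\delta$ and $x\cdot v\le-\delta$ on $\mathcal V$.

Let $R_0<|b|\le R$ and take such a rule for $x=b/|b|$. Apply this same rule $h=\lfloor\epsilon|b|\rfloor$ times in succession, to all the terms that appear. If $\epsilon$ is small and $R_0$ is large, every final index $b'$ satisfies
$$|b'|^2\le|b|^2-2\delta h|b|+Ch^2\le(1-c)^2|b|^2.$$
Along each branch of this expansion, the exponent $\lambda\cdot b''+a$ at the current index $b''$ stays in $(0,CR]$. It also strictly decreases, because the rule is adapted to $\lambda$. So the denominators met on a branch are $\chi(t^j)$ for distinct $j$.

Thus the product of the $\chi(t^j)$, over all rules and all $1\le j\le CR$, clears all denominators for all such $b$. There are at most $e^{CR}$ branches, and each step contributes a power $t^{O(R)}$. The resulting coefficients therefore have degree at most $CR^2$ and norm at most $e^{CR}$.

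Repeat with $(1-c)R$, $(1-c)^2R,\dots$ until $R_0$ is reached. The bounds add up as geometric series. ∎

## 3 A transformation formula

### 3.1 Proof of the key lemma

For $\operatorname{Re}\tau>0$ and $0<\operatorname{Re}s<1+\operatorname{Re}(1/\tau)$, Faddeev's quantum dilogarithm can be normalised as
$$\Phi(s)=\exp\int_{\mathbb R+\mathrm i0}\frac{e^{sv}}{(e^v-1)(e^{v/\tau}-1)}\,\frac{dv}v.$$
It is holomorphic in $(s,\tau)$. When $\operatorname{Im}\tau>0$, summing the residues at $v=2\pi\mathrm ik$ and $v=2\pi\mathrm ik\tau$, $k\geq1$, gives the classical product formula [F, Shi]
$$\Phi(s)=\frac{(e(s\tau);q)_\infty}{(\tilde q\,e(s);\tilde q)_\infty}.$$
Put $\phi(\nu)=\Phi(\nu+1)/\Phi(1)$. The product formula shows that
$$\phi(\nu)=(1-e(\nu))\,\phi(\nu+1/\tau),\qquad \phi(n-m/\tau)=\frac{(\tilde q;\tilde q)_m}{(q;q)_n}\quad(n\in\mathbb Z,\ m\in\mathbb N).\tag{3.1}$$

Choose $\rho\le1$ so that $|\arg\tau|<\pi/4$ on $\Omega$. By continuation, the first equation in (3.1) holds for all $\tau\in\Omega$. It extends $\phi$ holomorphically to $\operatorname{Re}\nu<\operatorname{Re}(1/\tau)$.

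In the integral, pass above $0$ along a semicircle of radius $c/(1+|s|)$. This bounds the integral by $C(1+|s|^2)$ on closed substrips. Together with (3.1), for a small $a>0$ and uniformly on $\Omega$, we get
$$|\phi(\nu)|\le Ce^{C_0|\nu|^2}\qquad\text{for }-1-\operatorname{Re}(1/\tau)\le\operatorname{Re}\nu\le a.\tag{3.2}$$

Let $g=C_0+1$. For $\operatorname{Re}\nu\ne0$ define
$$\psi(\nu)=\frac{e^{-g\nu^2}}{2\pi\mathrm i}\int_{-\mathrm i\infty}^{\mathrm i\infty}\frac{\phi(s)e^{gs^2}}{s-\nu}\,ds.$$
Moving the line of integration a distance $a$ away from $\nu$ shows that $|\psi(\nu)|\le C|e^{-g\nu^2}|$. On the imaginary axis, the left boundary value of $\psi$ exceeds the right one by $\phi$. Hence the function $\eta$, equal to $\phi-\psi$ for $\operatorname{Re}\nu<0$ and to $-\psi$ for $\operatorname{Re}\nu>0$, extends to an entire function of $\nu$, holomorphic in $\tau$. Set
$$\xi(\nu;\tau)=\eta(\nu)-(1-e(\nu))\,\eta(\nu+1/\tau).$$
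Outside the strip $-\operatorname{Re}(1/\tau)\le\operatorname{Re}\nu\le0$, the terms in $\phi$ are absent or cancel by (3.1). Inside it, (3.2) applies. This proves (1.3).

Finally, $e(n-m/\tau)=\tilde q^{\,m}$, so the series (1.4) telescopes. For large $m$, its partial sum up to $m$ is
$$\frac{\eta(n-m/\tau)}{(\tilde q;\tilde q)_m}=\frac1{(q;q)_n}-\frac{\psi(n-m/\tau)}{(\tilde q;\tilde q)_m}.$$
The last term tends to zero because $|\arg\tau|<\pi/4$. ∎

### 3.2 Transforming Nahm sums

We now view series in $t$ as $M$-periodic functions of $\tau$, through $t=e(\tau/M)$. We write $y=\operatorname{Im}\tau$ and $\tilde t=e(-1/(M\tau))$.

For bounded $y>0$ we have $1/|(q)_n|\le e^{C/y}$. Admissibility gives $n^TAn/2+b\cdot n\ge c|n|^2-C|b|^2$ on $\mathbb N^r$. Hence
$$|\mathbf f_b(\tau)|\le\exp\bigl(Cy|b|^2+C/y\bigr),\qquad |F_i(\tau)|\le e^{C/y}.\tag{3.3}$$

**Proposition 3.1 (approximate factorisation).** *Let $I$ and $\Omega$ be as in Lemma 1.7, with $\rho$ small enough. For every $E\ge1$ there are a polynomial $D$ and holomorphic functions $Y_{ij}$ on $\Omega$ such that*
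$$|Y_{ij}(\tau)|\le\exp\bigl(C_1E|y|+C\sqrt E\bigr)\quad\text{on }\Omega,\tag{3.4}$$
*and, when $y>0$,*
$$\Bigl|D(\tilde t)F_i(\tau)-\sum_{j=1}^dY_{ij}(\tau)F_j(-1/\tau)\Bigr|\le\exp\bigl(-E+C\sqrt E+C/y\bigr),\tag{3.5}$$
$$|D(\tilde t)|\ge(cy)^{C\sqrt E}.\tag{3.6}$$
*The constants $\rho,c,C,C_1$ are computable. They depend on $I$ but not on $E$.*

*Proof.* Write $Q(n)=n^TAn/2$, and for $u\in\mathbb C^r$ put
$$\mathcal F(u;\tau)=\sum_{n\in\mathbb N^r}\frac{e(\tau Q(n)+u\cdot n)}{(q)_n},\qquad g_u(\nu)=e\bigl(\tau Q(\nu)+u\cdot\nu\bigr)\prod_i\xi(\nu_i;\tau).$$
We have $|e(\tau Q(\nu))|\le\exp(C\rho|\nu|^2+C|\operatorname{Re}\nu||\operatorname{Im}\nu|)$. So, for small $\rho$ and bounded $u$, (1.3) gives
$$|g_u(\nu)|\le C\exp\bigl(-c|\operatorname{Re}\nu|^2+C|\operatorname{Im}\nu|^2\bigr).$$
Thus $\Psi(u;\tau)=\int_{\mathbb R^r}g_u(\nu)\,d\nu$ is holomorphic on $\mathbb C^r\times\Omega$. Shifting the contour by $-\mathrm i\epsilon k$, with $\epsilon$ small, gives $|\Psi(u-k;\tau)|\le Ce^{-c|k|^2}$ for $k\in\mathbb Z^r$.

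Let $y>0$. Extend the sum $\mathcal F$ to $n\in\mathbb Z^r$, which adds only zero terms, and insert (1.4) for each $n_i$. With $\nu=n-m/\tau$, integrality of $A$ gives $e(\tau Q(n))=e(\tau Q(\nu))\,e(-Q(m)/\tau)$. Therefore
$$\mathcal F(u;\tau)=\sum_{m\in\mathbb N^r}\frac{e\bigl((u\cdot m-Q(m))/\tau\bigr)}{(\tilde q;\tilde q)_m}\sum_{n\in\mathbb Z^r}g_u(n-m/\tau).$$
By Poisson summation, continued analytically in the shift, the inner sum equals $\sum_k\Psi(u-k;\tau)\,e(-k\cdot m/\tau)$.

In either form, the absolute values of the inner terms add up to at most $Ce^{Cy^2|m|^2}$. The outer factor is at most $e^{-cy|m|^2+C|m|+C/y}$. So for small $\rho$ all interchanges are justified, and
$$\mathcal F(u;\tau)=\sum_{k\in\mathbb Z^r}\Psi(u-k;\tau)\,\mathcal F\Bigl(\frac{u-k}\tau;-\frac1\tau\Bigr),\tag{3.7}$$
locally uniformly in $u$.

Each $F_i$ is a linear combination of $u$-derivatives of $\mathcal F$, of order at most $M$, at finitely many points $u=\beta+b\tau$ with $\beta,b\in M^{-1}\mathbb Z^r$. At such a point,
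$$(u-k)/\tau=b+(k-\beta)(-1/\tau).$$
Differentiating (3.7), with Cauchy's estimates for $\Psi$, therefore gives
$$F_i(\tau)=\sum_{b'\in M^{-1}\mathbb Z^r}\Psi_{i,b'}(\tau)\cdot\mathbf f_{b'}(-1/\tau),$$
where the vectors $\Psi_{i,b'}$ are holomorphic on $\Omega$ and bounded by $Ce^{-c|b'|^2}$.

By (3.3), for small $\rho$ the terms with $|b'|>R$ contribute at most $\exp(-cR^2+C/y)$. Choose $R\ge1$ proportional to $\sqrt E$, so that $cR^2\ge E$. Multiply by $D=D_R$ and apply Proposition 2.3 to the remaining terms. Since $|\operatorname{Im}(-1/\tau)|\le C|y|$, this gives (3.4) and (3.5). Each factor of $D(\tilde t)$ has modulus at least $1-|\tilde t|\ge cy$, which gives (3.6). ∎

## 4 The zero estimate

Integrality of the coefficients enters through the following lemma.

**Lemma 4.1.** *Let $H\in\mathbb Z[\mathrm i]((t))$ be nonzero and convergent for $0<|t|<1$. Write $H=t^NH_0$ with $N=\operatorname{ord}_tH$.*

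1. *On every horizontal segment of length $M$ in the upper half-plane, the mean of $\log|H_0|$ is nonnegative.*
2. *If $|H_0|\le e^X$ on the line $y=y_0$, then the mean of $\bigl|\log|H_0|\bigr|$ on such a segment at height $y\ge y_0$ is at most $2X$.*

*Proof.* The constant term of $H_0$ has modulus at least 1, so the first claim is Jensen's inequality. The second follows from the first and the maximum principle. ∎

We now prove Theorem 1.5. Suppose that $H=\sum P_iF_i$ is nonzero, of order $N$, and that $N/B$ is large. We bound an auxiliary function from above and from below.

### 4.1 An auxiliary function

Let $K=2d+1$, and put
$$\tau_j(z)=\frac1{jM-z}\qquad(1\le j\le K).$$
Then $-1/\tau_j(z)=z-jM$. So at $\tau=\tau_j(z)$, both $\tilde t$ and $F_l(-1/\tau)=F_l(z)$ are independent of $j$.

Apply Proposition 3.1 with $I=[1/(KM+1),1]$. Fix $\rho_1<1/2$ so small that $\tau_j(z)\in\Omega$ and $C_1|\operatorname{Im}\tau_j(z)|\le1/10$ for $|z|\le\rho_1$. Put $\rho_2=e^{-10}\rho_1$. Let $\eta<\rho_2/4$ be a small positive number, to be fixed independently of $H$, and set
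$$n=\lceil N\eta^{3/4}\rceil,\qquad E=10n,\qquad \mathcal Q=\{z=x+\mathrm iy:\ |x|\le\rho_2/2,\ \eta\le y\le2\eta\}.$$

Let $Y_l=\sum_iP_i(t)Y_{il}$. By (3.4), $|Y_l(\tau_j(z))|\le\exp(n+C(\sqrt N+B))$ for $|z|\le\rho_1$.

Since $Kn>2dn$, there are complex polynomials $V_1,\dots,V_K$ of degree less than $n$, not all zero, such that
$$\sum_jV_j(z)\,Y_l(\tau_j(z))=O(z^{2n})\qquad(1\le l\le d).$$
Scale them so that $\max_j\max_{|z|\le\rho_2}|V_j(z)|=1$, and let this maximum be attained for $j=j_0$. Then $|V_j|\le e^{10n}$ for $|z|\le\rho_1$. Schwarz's lemma gains a factor $e^{-20n}$ on the smaller disc. So for $|z|\le\rho_2$, each of the $d$ sums above is at most $\exp(-9n+C(\sqrt N+B))$.

Define
$$\Sigma(z)=\sum_jV_j(z)\,H(\tau_j(z)).$$
By (3.3), (3.5) and (3.6),
$$|\Sigma(z)|\le\exp\bigl(-9n+C_\eta(\sqrt N+B)\bigr)\qquad(z\in\mathcal Q),\tag{4.1}$$
where $C_\eta$ depends also on $\eta$.

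### 4.2 A point where one term dominates

Discard the indices with $V_j=0$. On $\mathcal Q$ write
$$\log|V_j(z)H(\tau_j(z))|=\ell_j(x,y)+\epsilon_j(z),\qquad \ell_j(x,y)=\log|V_j(x)|-\frac{2\pi Ny}{M(jM-x)^2}.$$
The error $\epsilon_j$ has three sources.

- We replaced $V_j(z)$ by $V_j(x)$. A root $\alpha$ of $V_j$ contributes at most
$$\log\Bigl(1+\frac y{|x-\operatorname{Re}\alpha|}\Bigr)\le\Bigl(\frac y{|x-\operatorname{Re}\alpha|}\Bigr)^{1/2},$$
whose mean on $\mathcal Q$ is at most $C\sqrt\eta$.
- We replaced $\operatorname{Im}\tau_j(z)$ by $y/(jM-x)^2$. This contributes at most $CN\eta^3$.
- We omitted $\log|H_0(\tau_j(z))|$. By (3.3), Lemma 4.1 applies with $y_0=N^{-1/2}$ and $X=C(\sqrt N+B)$. The map $\tau_j$ sends $\mathcal Q$ injectively into $[0,1]\times[c\eta,2\eta]$, with Jacobian at least $c$. So, for $N$ large in terms of $\eta$, the mean absolute contribution is at most $C(\sqrt N+B)$.

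Altogether,
$$\operatorname*{mean}_{\mathcal Q}\ \sum_j|\epsilon_j|\le C\bigl(N\eta^{5/4}+\sqrt N+B\bigr).\tag{4.2}$$

We now remove three subsets of $\mathcal Q$.

First, for fixed $x$ the $\ell_j$ are affine in $y$, and their slopes differ pairwise by at least $cN$. So there is $\gamma>0$, independent of $\eta$, such that the set where two of them differ by less than $\gamma N\eta$ has relative area at most $1/8$.

Second, take $\eta$ small and then $N/B$ large. By (4.2), the set where $\sum|\epsilon_j|>\gamma N\eta/2$ has relative area at most $1/8$.

Third, for any $\alpha\in\mathbb C$, the mean of $\log\bigl((\rho_2+|\alpha|)/|x-\alpha|\bigr)$ over $|x|\le\rho_2/2$ is at most $1+\log4<3$. Factorising $V_{j_0}$, we see that the nonnegative function $-\log|V_{j_0}(x)|$ has mean at most $3n$. So the set where it exceeds $6n$ has relative area at most $1/2$.

Choose $z$ outside these three sets. There the largest term of $\Sigma(z)$ exceeds each other term by a factor at least $e^{\gamma N\eta/2}\ge2K$. Hence
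$$|\Sigma(z)|\ge\tfrac12|V_{j_0}(z)H(\tau_{j_0}(z))|\ge\tfrac12e^{-6n-CN\eta}\ge e^{-7n},$$
again for $\eta$ small and $N$ large.

With $\eta$ now fixed, (4.1) gives $2N\eta^{3/4}\le C_\eta(\sqrt N+B)$. This fails once $N/B$ exceeds a computable $\Lambda$. Theorem 1.5 follows. ∎

## 5 The descent

### 5.1 Relations of small norm

**Lemma 5.1.** *Let $m$ be a large integer. If a subfamily of $F_1,\dots,F_d$ satisfies a nontrivial relation over $\mathbb Z[t^{\pm1}]$ of degree at most $m$, then it satisfies one of degree at most $2m$ and norm at most $e^{C\sqrt m}$.*

*Proof.* Take as unknowns the coefficients of Laurent polynomials $P_i$ of degree at most $2m$, indexed by the subfamily. Their number is $u\le d(4m+1)$. Impose the linear equations $\operatorname{ord}_t\sum P_iF_i>2\Lambda m$. By (3.3) and Cauchy's inequality, these equations have integer coefficients bounded by $X=e^{C\sqrt m}$.

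Multiplying the given relation by $t^j$, $|j|\le m$, gives $2m+1$ independent solutions. So the rank $\varrho$ of the system satisfies $\varrho/(u-\varrho)\le2d$. Siegel's lemma gives a nonzero integer solution bounded by $(uX)^{\varrho/(u-\varrho)}\le e^{C\sqrt m}$. By Theorem 1.5 with $B=2m$, it is an exact relation. ∎

### 5.2 Proof of Theorem 1.6

Renumber so that $F_1,\dots,F_k$ is a basis of the $\mathbb Q(t)$-span of the $F_i$. We may assume $k<d$. We do not know $k$ or this numbering, but no constant below depends on them.

Let $m$ be the least integer such that, for every $l>k$, the series $F_1,\dots,F_k,F_l$ satisfy a nontrivial relation of degree at most $m$. Suppose that $m$ is large. We show that any $k+1$ of the $F_i$ then satisfy a nontrivial relation of degree at most $m/2$. This contradiction bounds $m$, and Lemma 5.1 then gives the theorem.

*Step 1: a factorisation with only $k$ terms.* Multiply together the leading coefficients of the relations from Lemma 5.1. We obtain $G_0\ne0$ and $G_{lj}$ in $\mathbb Z[t^{\pm1}]$, of degree at most $2dm$ and norm at most $e^{C\sqrt m}$, such that
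$$G_0F_l=\sum_{j=1}^kG_{lj}F_j\qquad(1\le l\le d).$$
Set
$$\kappa=\frac1{16d},\qquad \sigma=\frac{\pi\kappa}M,\qquad \ell=(1+2\kappa)M,\qquad I=[8d,8d+\ell].$$
Apply Proposition 3.1 to $I$ with $E=\sigma m/C_1$, and put $Z_{ij}=\sum_lY_{il}\,G_{lj}(\tilde t)$.

On $\Omega$ we have $|\operatorname{Im}(-1/\tau)|\le|y|/(64d^2)$. Hence $|G_{lj}(\tilde t)|\le\exp(\sigma m|y|+C\sqrt m)$, and
$$|Z_{ij}(\tau)|\le\exp\bigl(2\sigma m|y|+C\sqrt m\bigr)\quad\text{on }\Omega.\tag{5.1}$$

Let $\mathcal Q$ now be the rectangle
$$8d+\kappa M\le\operatorname{Re}\tau\le8d+(1+\kappa)M,\qquad m^{-1/2}\le y\le2m^{-1/2}.$$
Its width is one full period. On $\mathcal Q$, (3.5) gives
$$\Bigl|G_0(\tilde t)D(\tilde t)F_i(\tau)-\sum_{j=1}^kZ_{ij}(\tau)F_j(-1/\tau)\Bigr|\le e^{-cm}.\tag{5.2}$$

*Step 2: the pigeonhole principle.* Let
$$h=m^{3/4},\qquad n=\lceil(1+2\kappa)(1+4\kappa)m\rceil,\qquad \omega(s)=\cos\bigl(\pi n(s-8d)/\ell\bigr).$$
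The function $\omega$ has exactly $n$ zeros $s_1,\dots,s_n$ in $\Omega$, all real. Since $n\le(1+8\kappa)m$, we have $2kn\le(2k+1)m$.

Fix $k+1$ indices $i$. Consider Laurent polynomials $P_i$ of degree at most $m/2$ with Gaussian integer coefficients, and put
$$W_j=\sum_iP_i(t)Z_{ij}\qquad(1\le j\le k).$$
If the real and imaginary parts of the coefficients range over $[0,e^h]$, there are at least $\exp((2k+2)mh)$ choices.

By (5.1), the $kn$ numbers $W_j(s_\nu)$ are bounded by $e^{h+C\sqrt m}$. Divide their range in $\mathbb R^{2kn}$ into cubes of side $e^{-h/(4d)}$. The number of cubes is at most
$$\exp\Bigl((2k+1)m\bigl(h+\tfrac h{4d}+C\sqrt m\bigr)\Bigr)\le\exp\Bigl(\bigl(2k+\tfrac32\bigr)mh+Cm^{3/2}\Bigr).$$
For large $m$, two choices fall in the same cube. Their difference is a nonzero family $(P_i)$ with
$$\|P_i\|\le e^{h+C\sqrt m},\qquad |W_j(s_\nu)|\le2e^{-h/(4d)}\quad\text{for all }j,\nu.\tag{5.3}$$

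*Step 3: interpolation.* On $\Omega$,
$$|W_j(s)|\le\exp\bigl(h+C\sqrt m+(\pi/M+2\sigma)\,m\,|\operatorname{Im}s|\bigr).$$
On the boundary of $\Omega$,
$$|\omega(s)|\ge\tfrac14\exp\bigl((\pi/M+4\sigma)\,m\,|\operatorname{Im}s|\bigr).$$
For $\tau=x+\mathrm iy\in\mathcal Q$, integrate
$$\frac{W_j(s)\,e^{-\sigma m(s-x)^2}}{\omega(s)\,(s-\tau)}$$
around this boundary. Since $\rho\le1$, the integrand is at most
$$\exp\Bigl(h+C\sqrt m-\sigma m\bigl(|\operatorname{Im}s|+(\operatorname{Re}s-x)^2\bigr)\Bigr)\le e^{-cm}.$$
By (5.3), the residues at the $s_\nu$ have total size at most $C\sqrt m\,e^{-h/(4d)}$. The residue at $\tau$ is $W_j(\tau)e^{\sigma my^2}/\omega(\tau)$, and $|\omega(\tau)|\le e^{C\sqrt m}$. Therefore
$$|W_j(\tau)|\le\exp\bigl(-h/(4d)+C\sqrt m\bigr)\quad\text{on }\mathcal Q.\tag{5.4}$$

*Step 4: an exact relation.* Let $H=\sum P_iF_i$. By (3.3), (5.2) and (5.4),
$$|G_0(\tilde t)D(\tilde t)H(\tau)|\le\exp\bigl(-h/(4d)+C\sqrt m\bigr)\quad\text{on }\mathcal Q.$$
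By (3.6), $\log|D(\tilde t)|\ge-C\sqrt m\log m$ there.

The map $\tau\mapsto-1/\tau$ sends $\mathcal Q$ injectively into $[-1,0]\times(0,2m^{-1/2}]$, with Jacobian at least $c$. Since $|\operatorname{ord}_tG_0|\le2dm$ and $\|G_0\|\le e^{C\sqrt m}$, Lemma 4.1 shows that $\bigl|\log|G_0(\tilde t)|\bigr|$ has mean at most $C\sqrt m$ on $\mathcal Q$. Thus, if $H\ne0$,
$$\operatorname*{mean}_{\mathcal Q}\ \log|H|\le-\frac h{4d}+C\sqrt m\log m\le-\frac h{8d}.$$

On the other hand, by Lemma 4.1 this mean is at least $-3\pi N/(M\sqrt m)$, where $N=\operatorname{ord}_tH$. Hence $N\ge cm^{5/4}$. But Theorem 1.5 with $B=m$ gives $N\le\Lambda m$.

For large $m$ we conclude that $H=0$. Taking real or imaginary parts of the coefficients of the $P_i$ gives a nontrivial relation over $\mathbb Z[t^{\pm1}]$ of degree at most $m/2$, as required. ∎

### 5.3 The algorithm

*Proof of Theorem 1.3.* Proceed as follows.

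1. By Propositions 2.1 and 2.3, compute $U\neq0$, the generators $F_j$, and $c_{ij}\in\overline{\mathbb Q}(t)$ with $US_i=\sum_jc_{ij}F_j$.
2. Compute $\Lambda$ and $B_0\ge1$. List the finitely many $(P_1,\dots,P_d)\in\mathbb Z[t^{\pm1}]^d$ of degree at most $B_0$ and norm at most $e^{B_0}$. Keep those for which $\operatorname{ord}_t\sum P_jF_j>\Lambda B_0$. By Theorem 1.5 they are relations, and by Theorem 1.6 they span all relations over $\mathbb Q(t)$. As the $F_j$ have rational coefficients, they also span all relations over $\overline{\mathbb Q}(t)$.
3. By linear algebra, compute a basis of the relations between the $S_i$ over $\overline{\mathbb Q}(t)$.
4. Clear denominators, and split each relation according to the exponents of $t$ modulo $M$. Since $S_i\in\overline{\mathbb Q}((q))$, each piece is a power of $t$ times a relation over $\overline{\mathbb Q}(q)$. These relations span the solutions of (1.1), and we extract a basis. ∎

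*Proof of Corollary 1.4.* Periodic products and the constant 1 are multisums with $r=0$, which gives (1) and (2). A product of multisums is a multisum, so (3) follows by applying Theorem 1.3 to the monomials.

For (4), the series in question satisfy (2.4) with $T_i=1$, and all shifts are integral. The proof of Proposition 2.3 therefore computes finitely many of them which span the others over $\mathbb Q(q)$. Apply (1) to these. ∎

## 6 Conclusion and open problems

The linear identities between finitely many multisums, with coefficients rational in $q$, can always be listed completely. Several questions are not answered here.

- We have not tried to optimise $\Lambda$ and $B_0$, and the algorithm as described is not practical. Are there bounds small enough to treat the Kanade–Russell identities by computer?
- Corollary 1.4 finds the polynomial relations of any fixed degree. Can that degree be bounded as well, so that algebraic independence becomes decidable?
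- In Corollary 1.4 the products are part of the input. Can one decide whether a multisum is a combination of periodic products without being given them?
- The identities of [DJK] hold for every number of summations, while Theorem 1.3 treats one such number at a time. For families produced by a Bailey chain or lattice, do finitely many cases determine all the relations?
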